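# Explicit Optimal Rate List Decoding over Alphabets of Optimal Size

Claude

*Autonomous unpublished manuscript*

## Abstract

For every rate $R$ and every $\varepsilon>0$, we construct explicit codes over an alphabet of size $\exp(O(1/\varepsilon))$ that can be list decoded from a fraction $1-R-\varepsilon$ of worst-case errors with lists of size $O(1/\varepsilon^2)$. The alphabet size is optimal up to the constant in the exponent. Construction, encoding and decoding are deterministic and take time $O_\varepsilon(N^c)$, where $N$ is the block length and $c$ is an absolute constant. For list recovery from $\ell$ candidates per position, we obtain the optimal alphabet size $(2\ell)^{O(1/\varepsilon)}$ and list size $O(\ell/\varepsilon^2)$.

The codes come from a tame tower of function fields. We show that there is one differential equation, independent of both the received word and the block length, that is satisfied by any $\Theta(1/\varepsilon)$ messages lying in a common list. This lets us replace a union bound over received words by a dimension count, and a random subcode by an explicit generic one. The same count gives explicit subspace-evasive sets that match the probabilistic bound in every fixed dimension.

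# 1 Introduction

A code $C\subseteq\Sigma^N$ has rate $R=\frac1N\log_{|\Sigma|}|C|$. It is *$(\tau,\ell,L)$-list recoverable* if, for all sets $S_1,\dots,S_N\subseteq\Sigma$ of size at most $\ell$, at most $L$ codewords $\mathbf c$ have $c_i\in S_i$ in at least $(1-\tau)N$ positions. The case $\ell=1$ is list decoding from a fraction $\tau$ of errors.

Short lists are impossible beyond $\tau=1-R$. Random codes reach $\tau=1-R-\varepsilon$ with list size $O(\ell/\varepsilon)$ over an alphabet of size $(2\ell)^{O(1/\varepsilon)}$. For fixed $R$, a volume bound shows that an alphabet of size $(2\ell)^{\Omega(1/\varepsilon)}$ is necessary. The aim of the subject is to match random codes by explicit ones with efficient algorithms.

Guruswami and Xing [GX12] came close using folded algebraic-geometric codes. They achieved list size $O(1/\varepsilon)$ over an alphabet of size $\exp(\tilde O(1/\varepsilon^2))$. Two gaps remained: the exponent in the alphabet size was quadratically too large, and the construction was Monte Carlo. We close both, at the price of a factor $1/\varepsilon$ in the list size.

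**Theorem 1.1** (Main). *Fix $R,\varepsilon>0$ with $R+\varepsilon<1$ and an integer $\ell\ge1$. There is an infinite family of codes of rate at least $R$, over an alphabet of size $(2\ell)^{O(1/\varepsilon)}$, that are $(1-R-\varepsilon,\ \ell,\ 60\ell/\varepsilon^2)$-list recoverable. The code of block length $N$ can be constructed, encoded and list recovered deterministically in time $O_{\ell,\varepsilon}(N^c)$, where $c$ is an absolute constant.*

The pseudorandom ingredient of the proof also gives the following.

**Theorem 1.2.** *Fix a prime power $q$, an integer $r\ge1$ and $\varepsilon\in(0,1)$. For all large $n$, there is a subset of $\mathbb F_q^n$ of size at least $q^{(1-\varepsilon)n}$ that meets every $r$-dimensional affine subspace in at most $(r+1)/\varepsilon$ points. One can index into this set, and test membership in it, in deterministic polynomial time.*

Theorem 1.1 falls short of random codes in its list size, which is $O(\ell/\varepsilon^2)$ rather than $O(\ell/\varepsilon)$. It is also purely asymptotic: the smallest block length and the constant in the running time are very large functions of $\ell$ and $1/\varepsilon$.

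## 1.1 Prior and related work

The radius $1-R-\varepsilon$ was first attained by folded Reed-Solomon codes [GR08]. Their list size is now known to be $O(1/\varepsilon)$ [CZ25], but their alphabet grows with $N$. Deterministic versions of the algebraic-geometric approach [GX22, GRZ22] kept an alphabet of size $\exp(\tilde O(1/\varepsilon^2))$ and brought the list size down to $\exp(\mathrm{poly}(1/\varepsilon))$. Expander-based codes [JMST25, GGH26] attain list size $O(1/\varepsilon)$ over much larger constant alphabets.

The closest results are those of Brakensiek et al. [BCC+26]. The table compares list recovery at radius $1-R-\varepsilon$.

| Construction | Explicit | Alphabet size | List size |
|---|---|---|---|
| Random codes | no | $(2\ell)^{O(1/\varepsilon)}$ | $O(\ell/\varepsilon)$ |
| [GX12], $\ell=1$ | no | $\exp(\tilde O(1/\varepsilon^2))$ | $O(1/\varepsilon)$ |
| [GRZ22] | yes | $(\ell/\varepsilon)^{O(\ell/\varepsilon^2)}$ | $\exp(\mathrm{poly}(\ell/\varepsilon))$ |
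| [BCC+26] | yes | $(\ell/\varepsilon)^{O(\ell/\varepsilon^2)}$ | $\mathrm{poly}(\ell/\varepsilon)$ |
| [BCC+26] | yes | $\exp(\exp(O(\ell^2/\varepsilon^2)))$ | $O(\frac{\ell}{\varepsilon^2}\log\frac\ell\varepsilon)$ |
| Theorem 1.1 | yes | $(2\ell)^{O(1/\varepsilon)}$ | $O(\ell/\varepsilon^2)$ |

Our interpolation step uses the method of *hidden derivatives*. Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ26] introduced it to decode Reed-Solomon codes over large prime fields up to capacity; see also [Jer26, HKS26]. Their lists are polynomial in $N$, with an exponent depending on $\varepsilon$. A constant alphabet forces a fixed characteristic, where even Reed-Solomon codes can have superpolynomial lists [AGG26]. We therefore pass to a subcode.

Pruning lists by evasive sets goes back to [Gur11]. Dvir and Lovett [DL12] gave explicit subspace-evasive sets with intersection size $(r/\varepsilon)^r$, and [DKL14] treated varieties. For fixed $r$ and $\varepsilon$, the bound was improved to $O(\min\{r^2,\,r\log(r/\varepsilon)\}/\varepsilon)$ in [BCC+26], which asks for $O(r/\varepsilon)$. Theorem 1.2 answers that question for fixed $q$, $r$ and $\varepsilon$. The bound is optimal up to a constant factor when $\varepsilon$ is small and $r$ exceeds a constant multiple of $\log(1/\varepsilon)$ [ST24].

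## 1.2 Our techniques

**Algebraic ideas.** Hidden derivatives give a differential equation for the messages close to a received word. We use that equation for decoding. It depends on the received word, however, and gives only a very weak bound on the list size.

Our main idea is to interpolate a second time, for $m=\Theta(\ell/\varepsilon)$ members of a list together, without mentioning the received word. At every position, the values of these members satisfy one of at most $(\ell+1)^m$ patterns of equalities, and the collection of possible patterns is the same everywhere. The interpolation can therefore be carried out once, over the rational function field at the bottom of the tower. The resulting equation holds at every level and for every received word. It follows that, for fixed $L$, all $L$-tuples from all lists lie on a single variety of small dimension.

To use this variety we need coordinates in a large field. We obtain them by evaluating derivatives at a place that stays inert throughout the tower.

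**Pseudorandomness.** The graph of a generic polynomial map contains no tuple from a given variety of small dimension. This is the dimension-counting form of the random algebraic method [Buk15, ST24]. Because our variety does not depend on $N$, the bad maps lie on a hypersurface of bounded degree over the prime field. Suitable powers of a generator of a large extension field avoid that hypersurface, a classical device in algebraic complexity (compare [HS80]).

## 1.3 Organization

Section 2 defines the varieties that our subcode must evade. Section 3 describes the tower and its codes, and shows that their lists lie on such varieties. Section 4 constructs the evasive sets and proves Theorem 1.2. Section 5 combines the two parts and proves Theorem 1.1.

## 2 Varieties of small dimension

A *variety* is the zero set, over an algebraically closed field, of a collection of polynomials. It need not be irreducible. We use the following way of certifying that its dimension is small.

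**Definition 1** ($(r,B)$-systems). *Let $r<n$. An $(r,B)$-system in $n$ variables over a field $F$ consists of a nonzero polynomial $P_I$ over $F$ for every set $I$ of $r+1$ variables. The polynomial $P_I$ has degree at most $B$ and involves only the variables in $I$.*

**Observation 2.1.** *The zero set of an $(r,B)$-system has dimension at most $r$. Conversely, a variety in $\overline F^{\,n}$ of dimension at most $r<n$ lies in the zero set of an $(r,B)$-system over $F$, for some $B$.*

Indeed, a variety has dimension more than $r$ exactly when its projection to some $r+1$ coordinates is dense. The coefficients can be taken in $F$ because every nonzero polynomial over $\overline F$ divides a nonzero polynomial over $F$ in the same variables.

These systems can be reduced at a place. If $F$ is a function field, scale each $P_I$ so that the least valuation of its coefficients is zero. The reductions then form an $(r,B)$-system over the residue field, and every integral zero of the original system reduces to a zero of the new one.

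**Definition 2** (Evading a variety). *A set $\Gamma\subseteq\overline{\mathbb F}_p^{\,s}$ evades a variety $\mathcal V\subseteq(\overline{\mathbb F}_p^{\,s})^L$ if no tuple of $L$ distinct points of $\Gamma$ belongs to $\mathcal V$.*

## 3 Codes from a tame tower

We use the standard theory of function fields [Sti09]. The valuation at a place $P$ is written $v_P$.

### 3.1 Background on the tower

Let $p$ be an odd prime and $q=p^2$. For $\nu\ge1$, let $K=\mathbb F_q(x_0,\dots,x_\nu)$, where
$$x_{i+1}^2=\frac{x_i^2+1}{2x_i}.$$
Put $x=x_0$, $M=2^\nu$ and $h(x)=x(x^4-1)$. Garcia, Stichtenoth and Rück [GSR03] proved the following facts.

(i) $[K:\mathbb F_q(x)]=M$, and $\mathbb F_q$ is the full constant field of $K$.

(ii) Only the pole of $x$ and the five zeros of $h$ can ramify in $K$, and all ramification is tame.

(iii) There is a set $A\subseteq\mathbb F_q$ of size $N_0=2(p-1)$, independent of $\nu$, such that the zero of $x-\alpha$ splits completely in $K$ for every $\alpha\in A$.

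**Rational places.** Let $\mathbb P$ be the set of the $N=N_0M$ places above $A$. At a place above $\alpha$, the function $T=x-\alpha$ is a local parameter.

**Genus.** By (ii) and the Hurwitz formula, the genus $g$ satisfies $2g-2\le-2M+6(M-1)$. Hence $g\le2M-2$.

**Riemann-Roch spaces.** Let $G$ be the pole divisor of $x$, which has degree $M$. We work with the spaces $\mathcal L(aG)$ for integers $a\ge0$. The dimension of $\mathcal L(aG)$ is at least $(a-2)M$, and a nonzero element has at most $aM$ zeros, counted with multiplicity.

**A useful derivation.** Put $D=h(x)\,\frac{d}{dx}$. It preserves the valuation ring of every place that is not a pole of $x$, and
$$D\,\mathcal L(aG)\subseteq\mathcal L((a+4)G).\tag{1}$$
To see this, let $t$ be a local parameter at a place $P$ of ramification index $r$, and write $Df=h\cdot(df/dt)/(dx/dt)$. If $P$ is not a pole of $x$, then $v_P(dx/dt)=r-1\le v_P(h)$, so $Df$ is regular at $P$ whenever $f$ is. If $P$ is a pole of $x$, then $v_P(dx/dt)=-r-1$ and $v_P(h)=-5r$, so $v_P(Df)\ge v_P(f)-4r$.

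**An inert place.** Fix $\xi\in\mathbb F_{q^2}\setminus\mathbb F_q$ such that $(\xi^2+1)/(2\xi)$ is a nonsquare in $\mathbb F_{q^2}$. It exists because Hasse's bound for $y^2=2x(x^2+1)$ gives at least $(q^2-2q-3)/2>q$ elements of $\mathbb F_{q^2}$ with the nonsquare property. Let $\pi\in\mathbb F_q[x]$ be the minimal polynomial of $\xi$. The next argument is familiar from iterative constructions of irreducible polynomials [Coh92].

**Lemma 3.1.** *The place $\pi$ is inert in $K$. The place $E$ above it has a residue field $\mathbb F_E$ of size $q^{2M}$, and $\theta=x_\nu(E)$ has degree $M$ over $\mathbb F_{q^2}$.*

*Proof.* Put $\xi_0=\xi$ and $F_0=\mathbb F_{q^2}$. Suppose that $a_i=(\xi_i^2+1)/(2\xi_i)$ is a nonsquare in $F_i$, and put $\xi_{i+1}=\sqrt{a_i}$ and $F_{i+1}=F_i(\xi_{i+1})$. The norm of $a_{i+1}$ to $F_i$ is $-(a_i+1)^2/(4a_i)$. Since $-1$ is a square in $\mathbb F_q$, we have $a_i\ne-1$, and this norm is a nonsquare. So $a_{i+1}$ is a nonsquare in $F_{i+1}$.

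Thus the residue degree doubles at each level. The fields between $F_0$ and $F_\nu$ form a chain and $\xi_\nu\notin F_{\nu-1}$, so $F_0(\xi_\nu)=F_\nu$. □

We regard $\mathbb F_E$ as a subfield of $\overline{\mathbb F}_p$, with $x(E)=\xi$.

**Computation.** Lemma 3.1 shows that $K=\mathbb F_q(x_0,x_\nu)$. Successive resultants give a plane model of bidegree at most $(M,M)$. From such a model, Riemann-Roch spaces can be computed in polynomial time [Hes02, Die11], as can products, derivatives, valuations and residues. These computations are deterministic for fixed $q$, since polynomial factorization is [Ber70]. Below, "constant" means independent of $\nu$ and of the input. "Efficiently" means deterministically in time at most a constant times $N^c$, with $c$ absolute.

### 3.2 Defining the code in terms of derivatives at $E$

Let $1\le s<p-3$, and put
$$k=2s+4,\qquad \rho=\frac{k}{N_0}=\frac{s+2}{p-1}<1.$$
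A function $f\in\mathcal L(kG)$ is encoded as $(f(P))_{P\in\mathbb P}\in\mathbb F_q^N$. This map is injective because $kM<N$. No folding is used. We index the messages through the map
$$J(f)=\big(f(E),\,(Df)(E),\,\dots,\,(D^{s-1}f)(E)\big)\in\mathbb F_E^{\,s}.$$

**Claim 3.2.** *The $\mathbb F_q$-linear map $J:\mathcal L(kG)\to\mathbb F_E^{\,s}$ is surjective.*

*Proof.* The polynomial $\pi$ is a local parameter at $E$, and $D\pi=h\pi'$ is a unit there. Applying $D$ lowers $v_E$ by at most one. If $f=\pi^ju$ with $u$ a unit at $E$ and $j<s<p$, then
$$D^jf\equiv j!\,(D\pi)^ju\not\equiv0\pmod\pi.$$
So the kernel of $J$ is $\mathcal L(kG-sE)$. This divisor has degree $4M\ge2g-1$. By Riemann-Roch the kernel has codimension $2sM$, which is the dimension of $\mathbb F_E^{\,s}$ over $\mathbb F_q$. □

Fix an $\mathbb F_q$-linear right inverse $\kappa:\mathbb F_E^{\,s}\to\mathcal L(kG)$ of $J$. It can be computed efficiently.

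**Definition 3** (The base code). *For $\mathbf z\in\mathbb F_E^{\,s}$, let $\mathsf{Enc}(\mathbf z)=(\kappa(\mathbf z)(P))_{P\in\mathbb P}$.*

### 3.3 Differential equations for the lists

For the rest of Section 3, fix $\eta\in(0,1)$ and positive integers $\ell,m,d,w$ such that
$$\eta\ln d\ge\ln(\ell+1)+13,\qquad m\ge\ell/\eta,\qquad w=12md^2,\qquad w+2\le s<p-3.\tag{2}$$
Given sets $S_P\subseteq\mathbb F_q$ of size at most $\ell$, call $f\in\mathcal L(kG)$ *close* if $f(P)\in S_P$ for at least $(\rho+2\eta)N$ places $P\in\mathbb P$.

We use variables $Y_{i,j}$ with $j\ge0$, and give $Y_{i,j}$ *weight* $j$. For $Q\in K[Y]$ and a tuple of functions $\mathbf f=(f_i)$, let $Q[\mathbf f]$ be the result of substituting $D^jf_i$ for $Y_{i,j}$. Extend $D$ to $K[Y]$ by $DY_{i,j}=Y_{i,j+1}$, so that $(DQ)[\mathbf f]=D(Q[\mathbf f])$.

The next lemma is our form of interpolation with hidden derivatives. Its last sentence is what makes the construction explicit.

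**Lemma 3.3.** *Let $1\le t\le m$. For each $P\in\mathbb P$, let $\mathcal F_P$ be a family of at most $(\ell+1)^t$ affine subspaces of $\mathbb F_q^t$. One can efficiently find a nonzero polynomial $Q$ in the $Y_{i,j}$ with $1\le i\le t$ and $0\le j\le w$, of degree less than $p$ and with coefficients in $\mathcal L((N_0d+2)G)$, that has the following property. If $\mathbf f\in\mathcal L(kG)^t$ satisfies $\mathbf f(P)\in V_P$ for some choice of $V_P\in\mathcal F_P$ with*
$$\sum_{P\in\mathbb P}\operatorname{codim}V_P\ge(\rho+\eta)\,tN,\tag{3}$$
*then $Q[\mathbf f]=0$. If all the $\mathcal F_P$ equal one family $\mathcal F$, then $Q$ can be chosen in $\mathbb F_q[x][Y]$ and independently of $\nu$.*

*Proof.* Put $\gamma=\ln(\ell+1)+3$. To an affine subspace $V$ assign the multiplicity
$$\mu_V=\max\big\{0,\ \lfloor d\,(\operatorname{codim}V\cdot\ln d-\gamma t)\rfloor\big\}.$$
Let $n(W)$ be the number of monomials of weight at most $W$ in the variables $Y_{i,j}$ with $1\le i\le t$ and $j\ge1$. Let $n'(W)$ count those that also have degree at most $td(\ln d+4)$.

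*Unknowns.* For an integer $0\le W\le12td^2$ chosen below, we allow in $Q$ the products of a monomial counted by $n'(W)$ with a monomial $\prod_iY_{i,0}^{b_i}$ in which all $b_i<d$. The coefficient space has dimension at least $Nd$. So there are at least $Nd^{t+1}n'(W)$ unknowns over $\mathbb F_q$. The degree of $Q$ is at most $td(\ln d+5)\le w<p$.

*Equations.* Fix $P$ above $\alpha$, and fix $V\in\mathcal F_P$ of dimension $v$. Consider the series
$$g_i=y_i+\sum_{j\ge1}c_{i,j}T^j\qquad(1\le i\le t).$$
Here $(y_1,\dots,y_t)$ is an affine parametrization of $V$ by $v$ indeterminates, and each $c_{i,j}$ is an indeterminate of weight $j$. Expand the coefficients of $Q$ at $P$, and let $D$ act as $h(\alpha+T)\frac{d}{dT}$. We require that
$$Q[\mathbf g]\equiv0\pmod{T^{\mu_V}}\tag{4}$$
identically in the indeterminates.

The coefficient of $T^a$ in $D^jg_i$ has weight at most $j+a$, and it involves $y_i$ only when $j=a=0$. Hence the coefficient of $T^a$ in $Q[\mathbf g]$ has weight at most $W+a$, and has degree at most $t(d-1)$ in the $v$ parameters. The number of monomials of that degree in the parameters is
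$$\binom{t(d-1)+v}{v}\le\frac{(td)^v}{v!}\le e^td^v.$$
So (4) amounts to at most $e^td^v\sum_{a<\mu_V}n(W+a)$ homogeneous linear equations.

*Choice of $W$.* Put $z=e^{-1/d}$ and $Z=\sum_{W\ge0}z^Wn(W)<\infty$. Then $\sum_Wz^Wn(W+a)\le z^{-a}Z$. By the choice of $\mu_V$, we also have $\sum_{a<\mu_V}z^{-a}\le d\cdot d^{\,t-v}e^{-\gamma t}$. The total number of equations, summed over $W$ with weights $z^W$, is therefore at most
$$N(\ell+1)^te^{(1-\gamma)t}d^{t+1}Z=e^{-2t}Nd^{t+1}Z.\tag{5}$$

To estimate the corresponding sum for the unknowns, choose a random monomial $\mathfrak m$ in the $Y_{i,j}$, $j\ge1$, with probability proportional to $z^{\operatorname{wt}\mathfrak m}$. Independently choose an integer $U\ge0$ with probability proportional to $z^U$. Then
$$\sum_{W\le12td^2}z^Wn'(W)=Z\cdot\Pr\big[\deg\mathfrak m\le td(\ln d+4)\ \text{ and }\ \operatorname{wt}\mathfrak m+U\le12td^2\big].$$
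The exponents in $\mathfrak m$ are independent geometric variables. That of $Y_{i,j}$ has mean $1/(e^{j/d}-1)\le d/j$ and variance $1/(4\sinh^2(j/2d))\le d^2/j^2$. Also $\mathbb E\,U\le d$. Consequently
$$\mathbb E\deg\mathfrak m\le td\Big(1+\ln d+\int_1^\infty\frac{du}{e^u-1}\Big)\le td(\ln d+2),\qquad \operatorname{Var}(\deg\mathfrak m)\le2td^2,$$
$$\mathbb E(\operatorname{wt}\mathfrak m+U)\le td^2\int_0^\infty\frac{u\,du}{e^u-1}+d\le3td^2.$$
By the inequalities of Chebyshev and Markov, the probability above is at least $1-\frac12-\frac14=\frac14$. The weighted number of unknowns is thus at least $\frac14Nd^{t+1}Z$, which exceeds (5). For some $W\le12td^2$ the linear system therefore has a nonzero solution $Q$. We find it by trying each $W$.

*Vanishing.* Let $\mathbf f$ be as in the statement. Its expansion at $P$ is a specialization of $\mathbf g$, so $v_P(Q[\mathbf f])\ge\mu_{V_P}$. By (3) and (2),
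$$\sum_P\mu_{V_P}\ge Ntd\big((\rho+\eta)\ln d-\gamma-1\big)\ge Ntd\,(\rho\ln d+9).$$
By (1), $Q[\mathbf f]$ lies in $\mathcal L(aG)$ for some $a\le N_0d+2+ktd(\ln d+5)+48td^2$. Since $k=\rho N_0<N_0$ and $N_0\ge2w\ge48d$, we get $aM\le Ntd\,(\rho\ln d+8)$. Hence $Q[\mathbf f]=0$.

*A single family.* Suppose that $\mathcal F_P=\mathcal F$ for all $P$. Take the coefficients of $Q$ to be polynomials in $x$ of degree less than $N_0d$. Then (4) depends only on $\alpha$ and $V$, and not on the place above $\alpha$. The counts of unknowns and equations both hold with $N_0$ in place of $N$, and the linear system does not involve $\nu$. The vanishing argument is unchanged. □

We will need an equation at which a given solution is nonsingular. By a *descendant* of $Q$ we mean $Q$ itself or a nonzero iterated partial derivative of $Q$ with respect to the variables $Y_{i,j}$.

**Claim 3.4.** *Let $Q\in K[Y]$ be nonzero of degree less than $p$, with $Q[\mathbf f]=0$. Then some nonconstant descendant $\tilde Q$ satisfies $\tilde Q[\mathbf f]=0$ and $(\partial\tilde Q/\partial Y_{i,j})[\mathbf f]\ne0$ for every variable $Y_{i,j}$ that occurs in $\tilde Q$.*

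*Proof.* Take a descendant of least degree among those that vanish at $\mathbf f$. It is nonconstant. Its degree is less than $p$, so its partial derivative in any variable that occurs is nonzero. That derivative is a descendant of smaller degree, and so does not vanish at $\mathbf f$. □

We also record the effect of $D$. Suppose that $Y_{i,r}$ occurs in $\tilde Q$, and that $r$ is largest with this property for the index $i$. Then for $j\ge1$,
$$D^j\tilde Q=\frac{\partial\tilde Q}{\partial Y_{i,r}}\,Y_{i,r+j}+\big(\text{terms involving no }Y_{i,j'}\text{ with }j'\ge r+j\big).\tag{6}$$

***One variety for all lists.*** We can now prove the structural statement behind the bound on the list size.

**Lemma 3.5.** *Let $L\ge m$, and suppose that $r_L:=(m-1)s+Lw$ is less than $Ls$. There is a variety $\mathcal V_L\subseteq(\overline{\mathbb F}_p^{\,s})^L$ of dimension at most $r_L$, independent of $\nu$ and of the sets $S_P$, that contains $(J(f_1),\dots,J(f_L))$ whenever $f_1,\dots,f_L$ are all close.*

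*Proof.* For each labelling $\lambda:[m]\to\{0,1,\dots,\ell\}$, put
$$V_\lambda=\{\mathbf y\in\mathbb F_q^m:\ y_i=y_{i'}\text{ whenever }\lambda(i)=\lambda(i')\ne0\}.$$
Its codimension is at least $|\{i:\lambda(i)\ne0\}|-\ell$. Apply Lemma 3.3 with $t=m$ to this single family, and fix the resulting $Q\in\mathbb F_q[x][Y]$.

Take any $m$ close functions. At a place $P$, label each one by the index of its value in $S_P$, or by $0$ if its value is not in $S_P$. The codimensions of the resulting subspaces add up to at least
$$m(\rho+2\eta)N-\ell N\ge(\rho+\eta)mN.$$
So $Q$ vanishes on every $m$-tuple of close functions.

Now let $\mathbf f=(f_1,\dots,f_L)$ consist of close functions. Starting with the index set $[L]$, repeat the following step while at least $m$ indices remain. Choose $m$ remaining indices, write $Q$ in their variables, and take a descendant as in Claim 3.4. Then delete one index that occurs in this descendant.

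This produces polynomials $Q_1,\dots,Q_{L-m+1}$ and indices $i_1,\dots,i_{L-m+1}$. The index $i_a$ occurs in $Q_a$ and in no later polynomial. Consider the equations
$$D^jQ_a=0\qquad(1\le a\le L-m+1,\quad0\le j<s-w).\tag{7}$$
Their coefficients lie in $\mathbb F_q[x]$, and they involve only the $Ls$ variables $Y_{i,j}$ with $j<s$. The point $\mathbf u=(D^jf_i)_{i\le L,\,j<s}\in K^{Ls}$ satisfies them.

Their gradients at $\mathbf u$ are linearly independent. Indeed, given a nontrivial linear combination, take the least $a$ that appears, and then the largest $j$ that appears with it. Let $Y_{i_a,r}$ be the highest variable of index $i_a$ in $Q_a$. By (6) and Claim 3.4, exactly one gradient in the combination has a nonzero entry at $Y_{i_a,r+j}$.

It follows that every component through $\mathbf u$ of the zero set of (7) over $\overline{\mathbb F_q(x)}$ has dimension at most
$$Ls-(L-m+1)(s-w)\le r_L.$$

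Only finitely many systems (7) can be formed from the fixed polynomial $Q$. Let $\mathcal Z$ be the union, over all of them, of the components of dimension at most $r_L$. Then $\mathcal Z$ depends neither on $\nu$ nor on the $S_P$, and it contains $\mathbf u$.

By Observation 2.1, some $(r_L,B')$-system over $\mathbb F_q(x)$ vanishes on $\mathcal Z$. Fix one and reduce it at $x=\xi$, and let $\mathcal V_L$ be the zero set of the reduced system. It has dimension at most $r_L$. The coordinates of $\mathbf u$ are regular at $E$, and their residues form the tuple $(J(f_1),\dots,J(f_L))$. So this tuple lies in $\mathcal V_L$. □

***Solving the differential equation.*** For the algorithm we use a second equation, which does depend on the input.

**Lemma 3.6.** *There is a constant $B$ with the following property. Given the sets $S_P$, one can efficiently compute a constant number of $(w+1,B)$-systems in $s$ variables over $\mathbb F_E$ such that, for every close $f$, the point $J(f)$ is a zero of one of them.*

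*Proof.* Apply Lemma 3.3 with $t=1$, letting $\mathcal F_P$ consist of the points of $S_P$ and the whole line. The resulting $Q(Y_0,\dots,Y_w)$ vanishes on every close $f$. We produce one system for each nonconstant descendant $\tilde Q$. By Claim 3.4, it suffices that this system vanish at $J(f)$ whenever $\tilde Q[f]=0$ and $H[f]\ne0$. Here $Y_r$ is the highest variable in $\tilde Q$, and $H=\partial\tilde Q/\partial Y_r$.

Solving (6) successively for $Y_{r+1},\dots,Y_{s-1}$ gives a power $H_0$ of $H$ and polynomials $R_j\in K[Y_0,\dots,Y_r]$ such that all these $f$ satisfy
$$D^jf=R_j[f]/H_0[f]\qquad(0\le j<s).$$
The degrees of $H_0$ and the $R_j$ are at most a constant $B_0$.

For each set $I$ of $w+2$ indices, we seek a nonzero $P_I$ of degree at most $B$ such that
$$H_0^B\,P_I\big((R_j/H_0)_{j\in I}\big)=0.$$
This is a homogeneous linear system over $K$, with $\binom{B+w+2}{w+2}$ unknowns and at most $\binom{BB_0+w+1}{w+1}$ equations. It has a nonzero solution once the constant $B$ is large enough. The $P_I$ vanish at $(D^jf)_{j<s}$, so their reductions at $E$ vanish at $J(f)$.

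A solution can be written down using minors. The computation of the $P_I$ then consists of a constant number of ring operations and applications of $D$, all inside $\mathcal L(aG)$ for a constant $a$. It is therefore efficient. □

## 4 Evasive sets from generic polynomials

In this section $p$ may be any prime. Fix integers $1\le b<s$ and a degree bound $\Lambda$. Let $F=(F_1,\dots,F_b)$ be a tuple of polynomials of degree at most $\Lambda$ in $s-b$ variables, and let $\mathbf c\in\overline{\mathbb F}_p^{\,n_1}$ list all their coefficients. Its graph is
$$\Gamma_{\mathbf c}=\{(\mathbf y,F(\mathbf y)):\ \mathbf y\in\overline{\mathbb F}_p^{\,s-b}\}\subseteq\overline{\mathbb F}_p^{\,s}.$$

### 4.1 Generic graphs are evasive

**Lemma 4.1.** *Let $L\le\Lambda+1$, and let $\mathcal V\subseteq(\overline{\mathbb F}_p^{\,s})^L$ have dimension less than $Lb$. There is a nonzero polynomial $\Phi$ over $\mathbb F_p$ such that $\Gamma_{\mathbf c}$ evades $\mathcal V$ whenever $\Phi(\mathbf c)\ne0$.*

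*Proof.* Consider the constructible set of pairs $(\mathbf z,\mathbf c)$ in which $\mathbf z\in\mathcal V$ consists of $L$ distinct points of $\Gamma_{\mathbf c}$. Distinct points of a graph differ in their first $s-b$ coordinates. Polynomials of degree at most $L-1$ can take arbitrary values at $L$ distinct points. So, for each $\mathbf z$, the admissible $\mathbf c$ form either the empty set or an affine space of dimension $n_1-Lb$.

The set of pairs therefore has dimension less than $n_1$, and some nonzero polynomial vanishes on its projection to the $\mathbf c$-space. Let $\Phi$ be the product of the conjugates of this polynomial over $\mathbb F_p$. □

### 4.2 Explicit construction and encoding

**Theorem 4.2.** *Fix finitely many varieties $\mathcal V^{(i)}\subseteq(\overline{\mathbb F}_p^{\,s})^{L_i}$ with $\dim\mathcal V^{(i)}<L_ib$, and put $\Lambda=\max_iL_i$. The following holds for all sufficiently large $u$. If $\theta$ has degree at least $u$ over $\mathbb F_p$, and*
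$$\mathbf c=\big(\theta,\ \theta^{\Delta},\ \dots,\ \theta^{\Delta^{n_1-1}}\big)\qquad\text{with }\Delta=\lfloor u^{1/n_1}\rfloor,$$
*then $\Gamma_{\mathbf c}$ evades every $\mathcal V^{(i)}$.*

*Proof.* Let $\Phi$ be the product of the polynomials given by Lemma 4.1. It does not depend on $u$, so $\Delta>\deg\Phi$ for large $u$. Then $\Phi(X,X^\Delta,\dots,X^{\Delta^{n_1-1}})$ is a nonzero polynomial over $\mathbb F_p$ of degree less than $\Delta^{n_1}\le u$. It cannot vanish at $\theta$. □

The construction never computes $\Phi$ or the varieties. Over a finite field $\mathbb F$ containing $\theta$, the graph has exactly $|\mathbb F|^{s-b}$ points, indexed by $\mathbf y\mapsto(\mathbf y,F(\mathbf y))$.

*Proof of Theorem 1.2.* Put $L=\lfloor(r+1)/\varepsilon\rfloor+1$, and choose $b,s$ with $(r+1)/L<b/s<\varepsilon$. For a matrix $(\lambda_{ij})\in\mathbb F_q^{L\times r}$, consider the linear space of tuples
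$$\Big(\mathbf z_0+\sum_{j=1}^r\lambda_{ij}\mathbf z_j\Big)_{i\le L},\qquad \mathbf z_0,\dots,\mathbf z_r\in\overline{\mathbb F}_q^{\,s}.$$
The union $\mathcal V$ of these finitely many spaces has dimension at most $(r+1)s<Lb$.

Let $u=\lfloor n/s\rfloor$, and construct $\mathbb F_{q^u}=\mathbb F_q(\theta)$ deterministically [Sho90]. Take the $\mathbb F_{q^u}$-points of the graph from Theorem 4.2, and embed $\mathbb F_{q^u}^{\,s}$ linearly in $\mathbb F_q^n$. For large $n$ this gives $q^{u(s-b)}\ge q^{(1-\varepsilon)n}$ points. Any $L$ of them in an $r$-dimensional affine subspace would form a tuple in $\mathcal V$. So such a subspace contains at most $L-1\le(r+1)/\varepsilon$ of them. □

### 4.3 Computing intersections with the graph

**Lemma 4.3.** *Fix $r<b$ and $B$. There are an integer $L'$ and a variety $\mathcal V'\subseteq(\overline{\mathbb F}_p^{\,s})^{L'}$ of dimension less than $L'b$ with the following property. If $\Gamma_{\mathbf c}$ evades $\mathcal V'$, then it contains fewer than $L'$ zeros of any $(r,B)$-system. If moreover $\mathbf c$ and the system are defined over a finite field $\mathbb F$, then these zeros in $\mathbb F^s$ can be found deterministically in time $O(\log^c|\mathbb F|)$. Here $c$ is absolute, and the implied constant depends on $p,s,B,\Lambda$.*

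*Proof.* Let $n_2$ be the number of coefficients in an $(r,B)$-system in $s$ variables, and put $L'=n_2+1$. By Observation 2.1, the pairs consisting of a system and $L'$ of its zeros form a constructible set of dimension at most $n_2+L'r<L'b$. Let $\mathcal V'$ be the closure of its projection to the tuples. This gives the first assertion.

The system and the equations of the graph thus have finitely many common zeros over $\overline{\mathbb F}_p$. Their number, degrees and number of variables are bounded. So a Gröbner basis computation with a bounded number of field operations yields, for each variable, a nonzero univariate polynomial of bounded degree in their ideal. We find its roots in $\mathbb F$ by Berlekamp's algorithm [Ber70], and test all combinations. □

## 5 Combining the tower codes and evasive sets

We now restrict the base code to the points of a generic graph.

**Theorem 5.1.** *Assume (2). Let $b$ and $L$ be integers with*
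$$w+2\le b<s,\qquad L(b-w)>(m-1)s.\tag{8}$$
*For all sufficiently large $\nu$, there is a code of length $N=2^{\nu+1}(p-1)$ over $\mathbb F_{p^2}$, of rate $(s-b)/(p-1)$, that is $(1-\rho-2\eta,\ \ell,\ L-1)$-list recoverable. It can be constructed, encoded and list recovered efficiently.*

*Proof.* By (8), we have $L\ge m$ and $(m-1)s+Lw<Lb$. So Lemma 3.5 gives a variety $\mathcal V_L$ of dimension less than $Lb$. Let $B$ be the constant from Lemma 3.6, and let $\mathcal V'$ be the variety from Lemma 4.3 with $r=w+1$. Neither variety depends on $\nu$.

By Lemma 3.1, the element $\theta\in\mathbb F_E$ has degree at least $M=2^\nu$ over $\mathbb F_p$. For large $\nu$, Theorem 4.2 with $u=M$ gives an explicit map $F$ over $\mathbb F_E$ whose graph evades both varieties. Our code has the encoding
$$\mathbf y\in\mathbb F_E^{\,s-b}\ \longmapsto\ \mathsf{Enc}(\mathbf y,F(\mathbf y)).$$
This map is injective and efficiently computable. The rate is $2M(s-b)/N=(s-b)/(p-1)$.

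Suppose that $L$ distinct codewords each agree with the sets $S_P$ in at least $(\rho+2\eta)N$ places. They come from distinct points $\mathbf z_1,\dots,\mathbf z_L$ of the graph, and the functions $\kappa(\mathbf z_i)$ are close. Since $J(\kappa(\mathbf z_i))=\mathbf z_i$, Lemma 3.5 puts $(\mathbf z_1,\dots,\mathbf z_L)$ in $\mathcal V_L$. This contradicts the choice of $F$.

To decode, compute the systems of Lemma 3.6, and intersect each with the graph using Lemma 4.3. This leaves a constant number of candidates, which include the whole list. Encode each candidate, and output those with enough agreement. □

It remains to choose the parameters.

*Proof of Theorem 1.1.* Put
$$\eta=\frac\varepsilon5,\qquad m=\Big\lceil\frac\ell\eta\Big\rceil,\qquad d=\Big\lceil\exp\frac{\ln(\ell+1)+13}{\eta}\Big\rceil,\qquad w=12md^2.$$
Let $p$ be the least prime with $p-1\ge2w/\eta^2$. Then $q=p^2\le(2\ell)^{O(1/\varepsilon)}$. Put
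$$s=\lceil(R+2\eta)(p-1)\rceil,\qquad b=\lceil\eta s\rceil,\qquad L=\lceil2m/\eta\rceil.$$

Since $R+5\eta<1$ and $\eta(p-1)>3$, we have $s<p-3$. Also $\eta s\ge2\eta^2(p-1)\ge4w$. Hence $w+2\le b<s$ and $L(b-w)\ge\frac34L\eta s>ms$. Conditions (2) and (8) therefore hold.

The rate is
$$\frac{s-b}{p-1}\ge R+2\eta-\eta-\frac1{p-1}\ge R.$$
The required fraction of agreement is
$$\rho+2\eta\le R+4\eta+\frac3{p-1}\le R+\varepsilon.$$
Finally, $m\le\frac65\ell/\eta$, so the list size is $L-1<2m/\eta\le60\ell/\varepsilon^2$. □

The two factors of $1/\varepsilon$ in the list size arise separately. The differential equation constrains only tuples of about $\ell/\varepsilon$ messages, so the variety $\mathcal V_L$ leaves that many messages free. The subcode then removes only an $\varepsilon$ fraction of the dimension of each message. A union bound counts received words instead, and these amount to about $\ell$ messages. Capturing that count algebraically would give explicit codes matching random codes in radius, alphabet size and list size at once. We leave this open.
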